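# On the completeness of quasinormal modes of convex dielectric resonators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Modal methods for open resonators presuppose that the quasinormal modes (resonant states) are complete inside the resonator. To our knowledge this has been proved only for geometries which reduce to ordinary differential equations. We prove it for the scalar wave equation and for Maxwell's equations in every smooth, strictly convex, lossless body in $\mathbb R^3$ with a homogeneous dielectric surface layer. Below this arbitrarily thin layer the material may be anisotropic and merely bounded and measurable. The high frequency modes near the real axis suffice, together with possible bound states. We also show that completeness holds for Baire generic bounded media, with no condition at the surface.

**MSC:** 35B34, 35P10, 35Q61, 78A45

**Keywords:** quasinormal modes, scattering resonances, Maxwell's equations, completeness, Keldysh theorem

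## 1 Introduction

Energy escapes from an open resonator, so its characteristic frequencies are complex. The associated fields are called quasinormal modes or resonant states. They are a standard tool in photonics [11, 12], and they serve as trial functions in perturbation methods [18]. Such methods require the modes to be complete inside the resonator. This is far from automatic: the problem is nonselfadjoint, the modes grow at infinity, and free space has no modes at all. Completeness is known for one-dimensional cavities with a discontinuity [14] and for dielectric spheres [13, 15]. For other shapes it is assumed or tested numerically, see [11, 12]. We know of no proof for a three-dimensional body without spherical symmetry, not even for a homogeneous ellipsoid.

The closest rigorous results concern the resonances rather than the modes. For the scalar problem with a homogeneous strictly convex body, Cardoso, Popov and Vodev [2] count the resonances near the real axis. Galkowski [4] obtains resonance free regions, including the effect of the Brewster angle. Resonance expansions [3, 21] describe waves up to a remainder, and do not exclude data orthogonal to all modes. For the interior transmission problem completeness is known [6, 19], but the proofs use resolvent bounds along rays which are unavailable for resonances.

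Our starting point is Halla's treatment of nonselfadjoint Steklov problems [7]. He removes an infinite dimensional kernel by a block triangular decomposition. He then exploits that Keldysh's theorem needs only membership in *some* Schatten class, which admits rough coefficients. The theorem itself does not cover resonances, because the problem is transcendental in the frequency. However, its mechanism survives. The resolvent applied to a vector orthogonal to all modes has no poles, and any Schatten estimate allows a Phragmén–Lindelöf argument in a thin region around the real axis.

Two further steps are needed. The first is a resolvent bound on the lower edge of that region. For Maxwell's equations it comes from a triangular form of the transmission conditions. The second replaces the final appeal to Liouville's theorem, since we have no bounds deep in the lower half-plane. We show that a source orthogonal to all modes hardly radiates at high frequencies and is therefore regular. A compactness-uniqueness argument in the manner of Bardos, Lebeau and Rauch [1] then shows that it vanishes.

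We study the outgoing solutions of
$$\operatorname{curl}\mu^{-1}\operatorname{curl}E-k^2\epsilon E=0\quad\text{in }\mathbb R^3$$
and of its scalar counterpart. Section 2 defines the modes and reduces completeness to a regularity statement. Section 3 contains the boundary estimates. Completeness is proved in Theorem 4.2 for the scalar equation and in Theorem 5.2 for Maxwell's equations. Section 6 treats perturbations of the material and proves generic completeness in Theorem 6.2.

Throughout, completeness means that finite linear combinations are dense. We do not claim a basis property. Absorbing or dispersive materials remain open, as do individual bodies whose outer surface is nonconvex or has edges.

## 2 Notation and framework

The following two assumptions hold throughout.

**Assumption 2.1.** $D\subset\mathbb R^3$ is a bounded convex domain whose boundary $\Gamma$ is $C^\infty$ and has positive principal curvatures.

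**Assumption 2.2.** The matrix functions $\epsilon,\mu\in L^\infty(\mathbb R^3)^{3\times3}$ are real, symmetric, uniformly positive definite, and equal to the identity outside $D$. In the scalar case $\epsilon$ is scalar.

Functions on $D$ are extended by zero, and $D_\delta:=\{x\in D:\operatorname{dist}(x,\Gamma)<\delta\}$. We equip $L^2$ with $\langle u,u'\rangle_\epsilon:=\int\epsilon u\cdot\overline{u'}$. Let
$$L:=-\epsilon^{-1}\operatorname{div}\mu^{-1}\nabla\qquad\text{or}\qquad L:=\epsilon^{-1}\operatorname{curl}\mu^{-1}\operatorname{curl}$$
be the selfadjoint operator with form domain $H^1(\mathbb R^3)$ or $H(\operatorname{curl};\mathbb R^3)$.

In the scalar case put $P:=L$. In the Maxwell case put $P:=L+A$ with $A:=-\nabla\operatorname{div}\epsilon$. The orthogonal decomposition $\ker(\operatorname{div}\epsilon)\oplus\ker\operatorname{curl}$ reduces both $L$ and $A$, with $A$ vanishing on the first summand and $L$ on the second. Thus $P$ is selfadjoint, $\|Lu\|_\epsilon\le\|Pu\|_\epsilon$, and $P=-\Delta$ outside $\overline D$. For $\operatorname{Im}k>0$ the resolvents $R(k):=(L-k^2)^{-1}$ and $R_P(k):=(P-k^2)^{-1}$ satisfy
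$$R(k)=k^{-2}\big(LR_P(k)-I\big).\tag{2.1}$$

Let $\mathfrak S_4$ be the Schatten class of order four.

**Lemma 2.3.** *Let $\Omega$ be $D$ or a ball. The embeddings of $H^1(\Omega)$ and of $\{E\in H_0(\operatorname{curl};\Omega):\operatorname{div}\epsilon E\in L^2(\Omega)\}$ into $L^2$ belong to $\mathfrak S_4$.*

*Proof.* The embeddings $H^1\to L^2$ and $L^2\to H^{-1}$ have singular values $O(j^{-1/3})$. Use the Helmholtz decomposition $E=E_1+\nabla p$ with $p\in H_0^1(\Omega)$ and $\operatorname{div}E_1=0$. As $\Omega$ is smooth, the map $E\mapsto(E_1,\rho):=(E_1,\operatorname{div}\epsilon E)$ is bounded into $H^1\times L^2$. We recover $E$ by solving
$$\operatorname{div}\epsilon\nabla p=\rho-\operatorname{div}\epsilon E_1,\tag{2.2}$$
and this map is bounded from $L^2\times H^{-1}$ to $L^2$. Hence the embedding factors through one in $\mathfrak S_4$. ∎

Put $\gamma=\gamma(\lambda):=\lambda^{1/4}/4$. The next lemma uses the black box construction of Sjöstrand and Zworski, see [3, Chapter 4].

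**Lemma 2.4.** *The operator $R(k):L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically to $\mathbb C\setminus\{0\}$, with principal parts of finite rank. Let $\Omega\supset\overline D$ be a ball. For each large $\lambda$ there is a circle with centre $\lambda+i\gamma$ and radius in $[3\gamma,4\gamma]$ on which*
$$\|R(k)\|_{L^2(\Omega)\to L^2(\Omega)}\le\exp(e^{C\gamma}).$$

*Proof.* Choose $\zeta_0,\zeta_1,\zeta_2\in C_c^\infty(\Omega)$ with $\zeta_0=1$ near $\overline D$ and $\zeta_{j+1}=1$ near $\operatorname{supp}\zeta_j$. Let $R_0(k)$ be convolution with $e^{ik|x|}/(4\pi|x|)$, let $k_0:=\lambda+i\gamma$, and set
$$\begin{aligned}T(k)&:=(1-\zeta_0)R_0(k)(1-\zeta_1)+\zeta_2R_P(k_0)\zeta_1,\\ K(k)&:=[\Delta,\zeta_0]R_0(k)(1-\zeta_1)-[\Delta,\zeta_2]R_P(k_0)\zeta_1+(k_0^2-k^2)\zeta_2R_P(k_0)\zeta_1.\end{aligned}$$
Then $(P-k^2)T(k)=I+K(k)$. The first two terms of $K(k)$ map into $H^1(\Omega)$, and the third maps into the form domain of $P$. By Lemma 2.3, $K$ is an entire $\mathfrak S_4$-valued function on $L^2(\Omega)$.

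The spectral theorem gives $\|(P+1)^{1/2}R_P(k_0)\|\le C/\gamma$, and likewise for $R_0$. Hence $\|K(k_0)\|\le1/2$ for large $\lambda$. The analytic Fredholm theorem, the identity $R_P=T(I+K)^{-1}$ and (2.1) yield the continuation.

For $|k-k_0|\le22\gamma$ both $\|K(k)\|_{\mathfrak S_4}$ and $\|LT(k)\|$ are at most $e^{C\gamma}$. Put $d:=\det(I-K^4)$. By [5, Chapters IV and V], $|d|$ and $|d|\,\|(I-K^4)^{-1}\|$ are at most $\exp\|K\|_{\mathfrak S_4}^4$. Moreover $|d(k_0)|\ge\exp(-2\|K(k_0)\|^4_{\mathfrak S_4})$.

By Cartan's minimum modulus theorem [16, Chapter I, Theorem 11], a bound $|d/d(k_0)|\le e^M$ on this disc implies $|d/d(k_0)|\ge e^{-CM}$ on a circle of the stated kind. The claim follows from $(I+K)^{-1}=(I-K+K^2-K^3)(I-K^4)^{-1}$. ∎

A *resonance* is a pole $k_*\ne0$ of $R$. Its *resonant states* are the linear combinations of
$$\oint(k-k_*)^jR(k)f\,dk,\qquad j\ge0,\quad f\in L^2_{\rm comp},\tag{2.3}$$
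where the integral is over a small circle around $k_*$. They form a finite dimensional space which is annihilated by a power of $L-k_*^2$. As in Keldysh's theorem, generalized modes are thus included.

Each resonant state is locally in the range of $L$. Therefore its restriction to $D$ belongs to
$$X:=L^2(D)\qquad\text{or}\qquad X:=\{E\in L^2(D)^3:\operatorname{div}\epsilon E=0\text{ in }D\},$$
respectively. In the Maxwell case $L^2(D)^3=X\oplus\nabla H_0^1(D)$.

Fix any $\lambda_0>0$. Let $\Sigma$ consist of the real resonances, if there are any, and of the resonances with
$$|\operatorname{Re}k|>\lambda_0,\qquad\operatorname{Im}k>-|\operatorname{Re}k|^{1/4}.\tag{2.4}$$
Let $Z$ be the orthogonal complement in $X$ of the resonant states belonging to $\Sigma$.

**Lemma 2.5.** *The space $Z$ is invariant under complex conjugation. It consists of those $g\in X$ for which $R(k)g$ has no pole in $\Sigma$. If $Z\subset\operatorname{dom}L$, then $Z=\{0\}$.*

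*Proof.* The identities $\overline{R(k)f}=R(-\bar k)\bar f$ and $\langle R(k)g,\bar f\rangle_\epsilon=\langle R(k)f,\bar g\rangle_\epsilon$ persist under continuation. They give the first two claims.

Let $Z\subset\operatorname{dom}L$. For $g\in Z$ the function $Lg$ vanishes outside $D$, lies in $X$, and satisfies $R(k)Lg=g+k^2R(k)g$. Thus $LZ\subset Z$, and $L|_Z$ is bounded by the closed graph theorem. The unit ball of $Z$ is then bounded in $H_0^1(D)$ or in $H_0(\operatorname{curl};D)\cap X$. By Lemma 2.3, $Z$ has finite dimension.

If $Z\neq\{0\}$, it contains $g\ne0$ with $Lg=k_*^2g$ and $k_*\ge0$. If $k_*>0$, then $R(k)g=g/(k_*^2-k^2)$ has a pole in $\Sigma$, a contradiction. If $k_*=0$, then $\nabla g=0$ in the scalar case, and $g\in\nabla H_0^1(D)\cap X$ in the Maxwell case. Both force $g=0$. ∎

## 3 Cauchy data on a strictly convex surface

Fix $n>1$ and write $k=z/h$, with $h>0$ small and $z$ near $1$. Landau symbols refer to $h\to0$ and are uniform in $z$ and in the solutions considered. Let $\Theta:=-h^2\Delta_\Gamma$ and $\|v\|_s:=\|(1+\Theta)^{s/2}v\|_{L^2(\Gamma)}$. A *cutoff* is a smooth function $\chi:[0,\infty)\to[0,1]$ which is constant near infinity. We abbreviate $\chi(\Theta)v$ to $\chi v$.

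We use the semiclassical calculus $\Psi_h^j(\Gamma)$, including the sharp Gårding inequality, see [3, Appendix E] and [25]. Recall that if $f$ is a symbol of order $j$, then $f(\Theta)\in\Psi_h^{2j}$ has principal symbol $f(|\xi|^2)$ and is microsupported where $|\xi|^2\in\operatorname{supp}f$.

Let $\nu$ be the outer normal and $W:=\nabla_\Gamma\nu$. In the coordinates $x=y+s\nu(y)$ put $J:=\det(1+sW)$ and $G:=(1+sW)^{-2}$ on tangent vectors. For $q\in\{1,n\}$ the substitution $U=J^{1/2}u$ turns $(h^2\Delta+qz^2)u=0$ into
$$h^2\partial_s^2U+Q(s)U=0,\qquad Q(s):=qz^2+h^2\operatorname{div}_\Gamma G\nabla_\Gamma+h^2V,\tag{3.1}$$
where $V:=-J^{-1/2}(\partial_s^2+\operatorname{div}_\Gamma G\nabla_\Gamma)J^{1/2}$. The coefficients are holomorphic and bounded for $s$ near $0$ and for $|\arg s|\le\pi/3$.

We consider (3.1) on rays $s=\omega t$ with $t\ge0$ and $|\omega|=1$. A prime denotes $\partial_t$. In this section, norms without index are $L^2$-norms in $(t,y)$. The Cauchy data are $v:=u|_{s=0}$ and $w:=h\partial_su|_{s=0}$.

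The first lemma is the usual factorization into one-way equations.

**Lemma 3.1.** *Let $\chi$ be a cutoff supported in $[0,q)$ or in $(q,\infty)$. Let $b$ be a continuous branch of $(G(\omega t)\xi\cdot\xi-qz^2)^{1/2}$ for $|\xi|^2$ near $\operatorname{supp}\chi$, $z$ near $1$, and $0\le t\le t_0$ with $t_0$ small. There is $B(z)\in\Psi_h^1$, holomorphic and uniformly bounded in $z$, whose principal symbol near $\operatorname{supp}\chi$ is $b|_{t=0}$, with the following property. If $z$ is such that*
$$-\operatorname{Re}(\omega b)\ge ch^{3/4}\langle\xi\rangle\tag{3.2}$$
*for these $t,\xi$ and a fixed $c\in(0,1]$, then every smooth solution of (3.1) satisfies*
$$\|\chi(w-Bv)\|_0=O(h^\infty)\|U\|_{H^1((0,t_0)\times\Gamma)}.$$

*Proof.* Take a cutoff $\tilde\chi$ which equals one near $\operatorname{supp}\chi$ and is supported where $b$ is defined. Let $\mathcal B(t)$ have principal symbol $\tilde\chi b-(1-\tilde\chi)\bar\omega\langle\xi\rangle$. Choosing the lower order terms successively, by division by $2b$, we achieve
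$$\mathcal B^2+h\partial_s\mathcal B+Q=O(h^\infty)$$
microlocally near $\operatorname{supp}\chi$. Asymptotic summation preserves holomorphy in $z$.

Normalize $\|U\|_{H^1}=1$ and put $a:=(h\partial_s-\mathcal B)U$. Let $\zeta\in C_c^\infty([0,t_0))$ equal one near $0$, and put $f:=\zeta\chi a$. Then
$$e:=(h\partial_t+\omega\mathcal B)f=h\zeta'\chi a+\omega\zeta[\mathcal B,\chi]a+O(h^\infty).$$
Hence $\|e\|\le Ch\|f_1\|+O(h^\infty)$, where $f_1$ is formed like $f$ with slightly larger $\zeta$ and $\chi$. By (3.2) and the sharp Gårding inequality,
$$\tfrac h2\|f(0)\|_0^2+\tfrac c2h^{3/4}\|f\|^2\le\|e\|\,\|f\|.$$
So $\|f\|\le Ch^{1/4}\|f_1\|+O(h^\infty)$. Iteration over nested cutoffs shows that $f$ and $e$ are $O(h^\infty)$, and then so is $f(0)$. Take $B:=\mathcal B(0)-\frac h2\operatorname{tr}W$. ∎

With principal square roots define
$$b_+(r,z):=\begin{cases}i(z^2-r)^{1/2},&r\le1,\\-(r-z^2)^{1/2},&r>1,\end{cases}\qquad b_-(r,z):=\begin{cases}i(nz^2-r)^{1/2},&r\le n,\\(r-nz^2)^{1/2},&r>n.\end{cases}$$
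We write $b_\pm v$ for $b_\pm(\Theta,z)v$. Note that $b_\pm(\cdot,z)\to b_\pm(\cdot,1)$ uniformly as $z\to1$.

Given $m=m(h)>0$, we call a family $p=p(h)$ *small* (relative to $m$) if
$$\|p\|_{-1/2}=o(m),\qquad\|\chi p\|_0=O(hm)\quad\text{for every cutoff $\chi$ supported in }[0,1).$$
Further, $\chi_\eta$ denotes a cutoff which equals one for $|r-q|\le\eta$ and vanishes for $|r-q|\ge2\eta$.

For $\operatorname{Im}k>0$ let $N(k):H^{1/2}(\Gamma)\to H^{-1/2}(\Gamma)$ map $v$ to $\partial_\nu u$, where $u\in H^1(\mathbb R^3\setminus\overline D)$ solves $(\Delta+k^2)u=0$ with trace $v$. Both $N(k)$ and $u$ continue meromorphically to $\mathbb C$ [22, Chapter 9]. Green's representation formula for $u$ and the identity $N(k)^*=N(-\bar k)$ persist.

The next proof uses complex scaling up to the boundary, which is due to Sjöstrand and Zworski [20] and Hargé and Lebeau [8].

**Lemma 3.2.** *Let $\operatorname{Re}z=1$, $|\operatorname{Im}z|\le h^{3/4}$, and let $h$ be small. Then $\pm k$ are not poles of $N$, and $\|hN(\pm k)v\|_{-1/2}\le C\|v\|_{1/2}$. Moreover, $hN(k)v-b_+v$ is small relative to $\|v\|_{1/2}$.*

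*Proof.* It suffices to prove uniform estimates for $N(k)$, for smooth $v$ and $k$ not a pole. These exclude poles, and $N(-k)=N(\bar k)^*$. Let $u$ be the corresponding solution, which is smooth up to $\Gamma$. Put $m:=\|v\|_{1/2}+\|w\|_{-1/2}$, $q:=1$ and $\omega:=e^{i\pi/8}$.

*Rotation of the ray.* The squared distance in Green's formula is
$$|y-y'|^2+2s\,\nu(y)\cdot(y-y')+s^2,$$
and $\nu(y)\cdot(y-y')\ge0$ by convexity. For $|\arg s|\le\pi/3$ it avoids $(-\infty,0]$ and has modulus at least $\frac12(|y-y'|^2+|s|^2)$. Thus $u$ extends holomorphically in $s$ to this sector, and each $y$-derivative is $O(|s|^{-M})$ at $s=0$ for some $M$. Since $\operatorname{Im}(k\omega)>0$, $u$ and its derivatives decay exponentially on the ray $s=\omega t$.

Subtract from $u$ its Taylor polynomial of degree $j$ at $s=0$. The remainder is $O(s^j)$ on the real ray. The two constants theorem on annular sectors makes it $O(|s|^{cj-M})$ in a sector around the rotated ray, with $c>0$ independent of $j$. The same applies to $y$-derivatives. By Cauchy's estimates, $U$ is a smooth solution of (3.1) on the closed rotated ray, with the same Cauchy data.

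*Energy estimate.* The matrix $G(\omega t)$ is normal, with eigenvalues $g_j=(1+\omega t\kappa_j)^{-2}$, where $\kappa_j>0$ are the principal curvatures. With $\tau:=\min(t,1)$ we have $-\operatorname{Im}g_j\ge c\tau|g_j|$ and $\operatorname{Re}g_j\ge c|g_j|$. Testing (3.1) with $U$ and taking imaginary parts gives
$$F:=\|hU'\|^2+\big\|\tau^{1/2}|G|^{1/2}h\nabla_\Gamma U\big\|^2\le C\big(hm^2+h^{3/4}\|U\|^2\big).$$
Testing with $\tau U$ gives $\|\tau^{1/2}U\|^2\le CF+Ch^2\|U\|^2$. Splitting the ray at $t=h^{2/3}$ gives the elementary inequality
$$h^{2/3}\|U\|^2\le C\big(\|hU'\|^2+\|\tau^{1/2}U\|^2\big).$$
Since $3/4>2/3$, these three estimates yield $\|U\|^2\le Ch^{1/3}m^2$ and
$$\|hU'\|^2\le Chm^2.\tag{3.3}$$
The real part of the first tested identity now gives $\|U\|_{H^1((0,1)\times\Gamma)}\le Ch^{-1}m$.

*Nonglancing frequencies.* Away from $r=1$ the branch $b_+$ satisfies (3.2). Lemma 3.1 yields
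$$\|\chi(w-b_+v)\|_0=O(hm)\quad\text{for every cutoff with }1\notin\operatorname{supp}\chi.\tag{3.4}$$

*Glancing frequencies.* Let $0\le t\le h\eta^{-1/2}$, with $h$ small depending on $\eta$. By (3.3), $\|U(t)\|_0\le C\eta^{-1/4}m$. The operator $\chi_\eta Q(\omega t)$ has norm at most $C(\eta+t+h^{3/4})\le C\eta$. Hence, by (3.1), $\chi_\eta hU'$ varies by at most $C\eta^{1/4}m$ on this interval. By (3.3) its quadratic mean there is also at most $C\eta^{1/4}m$. Thus $\|\chi_\eta w\|_0\le C\eta^{1/4}m$.

Also $\|\chi_\eta b_+v\|_0\le C\eta^{1/2}m$. As $\eta$ is arbitrary, these bounds and (3.4) show that $w-b_+v$ is small relative to $m$. In particular $m\le C\|v\|_{1/2}$. ∎

The glancing estimate in the interior follows an idea of Vodev [23].

**Lemma 3.3.** *Let $z=1-\frac i4h^{3/4}$. Let $u$ solve $(h^2\Delta+nz^2)u=0$ in $D_{2\delta}$, be smooth up to $\Gamma$, and satisfy*
$$\|v\|_{1/2}+\|w\|_{-1/2}+h^{-1/8}\|u\|_{L^2(D_{2\delta})}\le Cm.$$
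*Then $\|h\nabla u\|_{L^2(D_\delta)}\le Ch^{1/8}m$, and $w-b_-v$ is small.*

*Proof.* The gradient bound is Caccioppoli's inequality, whose boundary term is $O(hm^2)$. Take $q=n$ and $\omega=-1$. Since $\operatorname{Im}z<0$, the branch $b_-$ satisfies (3.2) away from $r=n$. So the analogue of (3.4) holds, and it remains to show $\|\chi_\eta w\|_0\le C\eta^{1/4}m$ for $h$ small depending on $\eta$.

Write $Q=Q_0+in\operatorname{Im}z^2$ with $Q_0$ selfadjoint. The function $Y:=\chi_\eta U$ solves
$$h^2Y''+QY=hF,\qquad\|F(t)\|_0\le C_\eta\|U(t)\|_0.$$
For $t\le\eta$ we have $|\langle Q_0Y,Y\rangle|\le C\eta\|Y\|_0^2$ and $|\langle Q_0'Y,Y\rangle|\le C\|Y\|_0^2$. Let $\zeta\in C_c^\infty([0,\eta))$ satisfy $0\le\zeta\le1=\zeta(0)$. Testing with $\zeta^2Y$ gives
$$\|\zeta hY'\|^2\le C\eta h^{1/4}m^2+C_\eta hm^2\le C\eta h^{1/4}m^2.$$
The energy $e(t):=\|hY'\|_0^2+\langle Q_0Y,Y\rangle$ satisfies
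$$e'=2\operatorname{Re}\big\langle F-inh^{-1}(\operatorname{Im}z^2)Y,\,hY'\big\rangle+\langle Q_0'Y,Y\rangle.$$
Therefore
$$e(0)=-\int(\zeta e)'\,dt\le C_\eta h^{1/4}m^2+Ch^{-1/4}\|Y\|\,\|\zeta hY'\|\le C\eta^{1/2}m^2.$$
As $|\langle Q_0Y,Y\rangle|\le C\eta m^2$ at $t=0$, the claim follows. ∎

We now match the two sides. The symbol which arises may vanish, namely at the Brewster angle, where there is no reflection.

**Lemma 3.4.** *Let $z=1-\frac i4h^{3/4}$, $\beta>0$, $\beta^2n\ne1$ and $\|v\|_{1/2}\le Cm$. Suppose that $w^\pm-b_\pm v$ and $w^+-\beta w^-$ are small. Then $\|v\|_{1/2}+\|w^\pm\|_{-1/2}=o(m)$. If $\beta=1$, then $w^\pm$ and $h\nabla_\Gamma v$ are small.*

*Proof.* With $b:=b_+-\beta b_-$, the family $bv$ is small. Since $n>1$, we have $|b(r,1)|\ge c(1+r)^{1/2}$ for $r\ge1$. Choose a cutoff $\chi_0$ supported in $[0,1)$ which equals one near the zeros of $b(\cdot,1)$. Then $\|(1-\chi_0)v\|_{1/2}=o(m)$. Moreover,
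$$b\,(b_++\beta b_-)=(\beta^2n-1)z^2+(1-\beta^2)r.$$
The imaginary part shows that $|b|\ge ch^{3/4}$ on $[0,1)$. Hence $\|\chi_0v\|_0=O(h^{1/4}m)$, which proves the first claim.

For $\beta=1$ the same identity gives $|b|\ge c$ on $[0,1)$. So $\|\chi v\|_0=O(hm)$ for all cutoffs supported there, and the second claim follows. ∎

## 4 Completeness of scalar resonant states

In this section $L=-\epsilon^{-1}\operatorname{div}\mu^{-1}\nabla$.

**Assumption 4.1.** For some $\delta>0$ the coefficients equal scalar constants $\epsilon_0,\mu_0$ in $D_{2\delta}$, with $n:=\epsilon_0\mu_0>1$ and $\epsilon_0\ne\mu_0$.

**Theorem 4.2.** *Let Assumptions 2.1, 2.2 and 4.1 hold. For every $\lambda_0>0$, the restrictions to $D$ of the resonant states belonging to $\Sigma$ span a dense subspace of $L^2(D)$. In particular, $\Sigma$ is infinite.*

*Proof.* By Lemma 2.5 it suffices to show that each real $g\in Z$ with $\|g\|_\epsilon=1$ lies in $\operatorname{dom}L$. Put $u(k):=R(k)g$. This function is holomorphic in the region (2.4), and $u(-k)=\overline{u(\bar k)}$. For $|k|\ge1$ and a ball $\Omega\supset\overline D$, Caccioppoli's inequality gives
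$$\|u(k)\|_{H^1(D_\delta)}\le C\big(|k|^2\|R(k)g\|_{L^2(\Omega)}+1\big).\tag{4.1}$$

The difference $\psi(k):=u(k)-u(-k)$ solves the homogeneous equation in $\mathbb R^3$. In particular $(\Delta+nk^2)\psi=0$ in $D_{2\delta}$, and $\psi$ is smooth up to $\Gamma$ from both sides [17, Chapter 4]. Let $v$ be its trace, and let $w^+$ and $w^-$ be the exterior and interior values of $h\partial_\nu\psi$. Then
$$w^+=\mu_0^{-1}w^-.\tag{4.2}$$
With $f(k):=u(k)|_\Gamma$, the exterior normal derivative of $u(k)$ is $N(k)f(k)$, by continuation from $\operatorname{Im}k>0$. Hence
$$w^+=hN(\pm k)v+h\big(N(k)-N(-k)\big)f(\mp k).\tag{4.3}$$

*Step 1: a bound below the real axis.* Let $k=\lambda-i\gamma(\lambda)$ with $\lambda=1/h$ large, so that $z=1-\frac i4h^{3/4}$. Put
$$m:=\|v\|_{1/2}+\|w^+\|_{-1/2}+\|w^-\|_{-1/2}+h^{-2}.$$
As $\operatorname{Im}(-k)>0$, the spectral theorem and (4.1) give $\|u(-k)\|_{H^1(D_\delta)}\le Ch^{-1}$. Thus $\|f(-k)\|_{1/2}\le Chm$. By (4.3) and Lemma 3.2, $w^+-b_+v$ is small.

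The imaginary part of Green's formula in $D$ gives
$$|\operatorname{Im}k^2|\,\|\psi\|_{L^2(D)}^2\le Ch^{-1}m^2,\tag{4.4}$$
that is, $\|\psi\|_{L^2(D)}\le Ch^{1/8}m$. By Lemma 3.3, $w^--b_-v$ is small.

In view of (4.2), Lemma 3.4 applies with $\beta=\mu_0^{-1}$, because $\beta^2n=\epsilon_0/\mu_0\ne1$. It gives $m\le2h^{-2}$. The gradient bound of Lemma 3.3 then yields
$$\|u(k)\|_{H^1(D_\delta)}\le C|k|^3.\tag{4.5}$$

*Step 2: the Keldysh argument.* For large $\lambda_1$ let
$$S:=\{k:\operatorname{Re}k\ge\lambda_1,\ |\operatorname{Im}k|\le\gamma(\operatorname{Re}k)\}.$$
Estimate (4.5) holds on $\partial S$, by Step 1 on the lower edge and by the spectral theorem on the upper edge. The discs bounded by the circles of Lemma 2.4 lie in the region (2.4) and cover $S$. So the maximum principle and (4.1) give $\|u(k)\|_{H^1(D_\delta)}\le\exp(e^{C|k|^{1/4}})$ in $S$.

Since $\operatorname{Im}\sqrt k\to0$ as $k\to\infty$ in $S$, the function $k^{-3}\exp(-\alpha e^{\sqrt k})u(k)$ tends to zero there for each $\alpha>0$. We apply the maximum principle to it and let $\alpha\to0$. This proves (4.5) throughout $S$.

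*Step 3: the transversal waves in $\psi$ are negligible.* Let $|z-1|\le\frac18h^{3/4}$, so that $k=z/h$ and $\bar k$ lie in $S$. On this disc $\psi\in H^1(D_\delta)$, $v\in H^{1/2}(\Gamma)$ and $w^-\in H^{-1/2}(\Gamma)$ are holomorphic in $z$ and bounded by a fixed power of $h^{-1}$.

Let $\chi$ be a cutoff supported in $[0,n)$. Apply Lemma 3.1 with $q=n$, $\omega=-1$ and the two branches $\pm i(nz^2-G\xi\cdot\xi)^{1/2}$, and call the resulting operators $B_\pm(z)$. Condition (3.2) holds when $\mp\operatorname{Im}z\ge\frac1{16}h^{3/4}$.

Thus each of the holomorphic functions $\chi(w^--B_\pm v)$ is $O(h^\infty)$ on one third of the boundary circle and polynomially bounded on the rest. The logarithm of its norm is subharmonic, so it is $O(h^\infty)$ at the centre $z=1$.

The difference $B_+-B_-$ is elliptic on $\operatorname{supp}\chi$, and $\chi$ is arbitrary. Using (4.2), we obtain for real $k=1/h$ that
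$$\chi v,\ \chi w^-,\ \chi w^+=O(h^\infty)\quad\text{for every cutoff $\chi$ supported in }[0,n).\tag{4.6}$$

*Step 4: the radiated power is negligible.* Let $k=1/h$. Since $n>1$, there are cutoffs $\chi_0,\chi_1$ supported in $[0,n)$ with $\chi_0=1$ near $[0,1]$ and $\chi_1=1$ near $\operatorname{supp}\chi_0$.

By Lemma 3.2, Green's representation formula and Caccioppoli's inequality, the solution operators which define $N(\pm k)$ are polynomially bounded from $H^{1/2}(\Gamma)$ to $H^1$ of an exterior collar. Both solve the same equation (3.1), with $q=z=1$. Apply Lemma 3.1 with $\omega=1$, the cutoff $1-\chi_0$ and the negative branch. It gives one operator $B$ such that, for both signs,
$$(1-\chi_0)\big(hN(\pm k)-B\big)=O(h^\infty):H^{1/2}(\Gamma)\to L^2(\Gamma).$$
Consequently $(1-\chi_0)(N(k)-N(-k))$ and $(1-\chi_1)N(k)\chi_0$ are $O(h^\infty)$. So is the adjoint $\chi_0N(-k)(1-\chi_1)$ of the latter. Now (4.3) and (4.6) give
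$$h\big(N(k)-N(-k)\big)f(k)=\chi_0w^+-h\chi_0N(-k)\chi_1v+O(h^\infty)=O(h^\infty).$$
Since $N(-k)=N(k)^*$, this implies
$$\operatorname{Im}\langle N(k)f(k),f(k)\rangle_{L^2(\Gamma)}=O(k^{-\infty}).\tag{4.7}$$

By Green's formula the left-hand side of (4.7) equals $\operatorname{Im}\langle R(k)g,g\rangle_\epsilon$. The function $\langle R(k)g,g\rangle_\epsilon$ is holomorphic near $(\lambda_0,\infty)$. By Stone's formula, the spectral measure of $g$ on $(\lambda_0^2,\infty)$ is absolutely continuous, with density $\pi^{-1}\operatorname{Im}\langle R(k)g,g\rangle_\epsilon$ at $k^2$. This density decays faster than any power, so $g\in\operatorname{dom}L$. ∎

**Remark 4.3 (Role of the assumptions).** Some contrast is necessary, since vacuum has no resonances. In Step 4 the condition $n>1$ ensures that every exterior ray meeting $\Gamma$, even tangentially, is coupled to a transversal interior ray. Strict convexity enters through Lemma 3.2. The material below the surface layer is handled only by energy estimates and Lemma 2.3. Hence it needs neither regularity nor a unique continuation property.

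## 5 Completeness of Maxwell resonant states

Now let $L=\epsilon^{-1}\operatorname{curl}\mu^{-1}\operatorname{curl}$.

**Assumption 5.1.** For some $\delta>0$ and some constant $n>1$ we have $\epsilon=nI$ and $\mu=I$ in $D_{2\delta}$.

**Theorem 5.2.** *Let Assumptions 2.1, 2.2 and 5.1 hold. For every $\lambda_0>0$, the restrictions to $D$ of the resonant states belonging to $\Sigma$ span a dense subspace of*
$$X=\{E\in L^2(D)^3:\operatorname{div}\epsilon E=0\text{ in }D\}.$$
*Together with the static fields $\nabla H_0^1(D)$ they are complete in $L^2(D)^3$. In particular, $\Sigma$ is infinite.*

*Proof.* Let $g\in Z$ be real with $\|g\|_\epsilon=1$, and let $E:=R(k)g$. We apply the four steps above to the Cartesian components of the rescaled magnetic field
$$u(k):=\mu^{-1}\operatorname{curl}R(k)g.$$

We have $\operatorname{curl}u=\epsilon(k^2E+g)$, and $\operatorname{div}u=0$ in $D_{2\delta}\cup(\mathbb R^3\setminus D)$. Hence $u$ is locally $H^1$ across $\Gamma$ and satisfies (4.1). Outside $D$ its components solve the Helmholtz equation, and they lie in $H^1$ if $\operatorname{Im}k>0$. Define $\psi,v,w^\pm,f$ as before. Then (4.3) holds componentwise.

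The field $\psi$ solves $\operatorname{curl}\epsilon^{-1}\operatorname{curl}\psi=k^2\mu\psi$ in $\mathbb R^3$, so $(\Delta+nk^2)\psi=0$ in $D_{2\delta}$. Solutions of the homogeneous Maxwell system are smooth up to a smooth interface between homogeneous media [24]. Thus $\psi$ is smooth up to $\Gamma$ from both sides.

*The transmission conditions.* Write $\nabla=\nu\partial_\nu+\nabla_\Gamma$. Since $\operatorname{div}\psi=0$ on both sides and the trace $v$ is common to both,
$$\nu\cdot w^+=\nu\cdot w^-.\tag{5.1}$$
On either side,
$$h\,\nu\times\operatorname{curl}\psi=\nu(\nu\cdot w^\pm)-w^\pm+h\nabla_\Gamma(\nu\cdot v)-hWv.\tag{5.2}$$
The continuity of $\nu\times\epsilon^{-1}\operatorname{curl}\psi$ therefore reads
$$w^+-n^{-1}w^-=(1-n^{-1})\big(\nu(\nu\cdot w^-)+h\nabla_\Gamma(\nu\cdot v)-hWv\big).\tag{5.3}$$
Up to the term $hWv$, the system (5.1), (5.3) is triangular. The first equation involves only normal components, and these form the source in the second.

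*Step 1.* Define $m$ as before. Green's formula in $D$ and (5.2) give (4.4). As before, $w^\pm-b_\pm v$ are small.

Multiplication by a smooth function $a$ preserves smallness, since $[\chi,a]=O(h)$. Moreover, $[b_\pm,a]v$ is small. Indeed, $b_\pm(\cdot,1)$ is a uniform limit of smooth symbols, which gives the bound $o(m)$. For a cutoff $\chi$ supported in $[0,1)$ we have
$$\chi[b_\pm,a]=[\chi b_\pm,a]-[\chi,a]b_\pm=O(h).$$
It follows that $\nu\cdot w^\pm-b_\pm(\nu\cdot v)$ are small.

By (5.1) and Lemma 3.4 with $\beta=1$, both $\nu\cdot w^-$ and $h\nabla_\Gamma(\nu\cdot v)$ are small. Hence the right-hand side of (5.3) is small. Now apply Lemma 3.4 to each Cartesian component with $\beta=1/n$, for which $\beta^2n=1/n\ne1$. This gives $m\le2h^{-2}$ and thus (4.5).

*Steps 2 to 4.* Step 2 is unchanged. In Step 3 we use (5.3) in place of (4.2). It expresses $w^+$ through differential operators on $\Gamma$ applied to $v$ and $w^-$, so (4.6) holds. Step 4 then gives (4.7).

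It remains to relate (4.7) to the spectral density. For real $k$ we have $u\sim|x|^{-1}e^{ik|x|}u_\infty(\hat x)$ at infinity, with $u_\infty$ tangential. Thus $E=k^{-2}\operatorname{curl}u$ has the far field $ik^{-1}\hat x\times u_\infty$. Green's formulas on large balls give
$$\operatorname{Im}\langle R(k)g,g\rangle_\epsilon=k^{-1}\|u_\infty\|_{L^2(S^2)}^2=k^{-2}\operatorname{Im}\langle N(k)f(k),f(k)\rangle_{L^2(\Gamma)}=O(k^{-\infty}).$$
By Stone's formula $g\in\operatorname{dom}L$, and Lemma 2.5 yields $Z=\{0\}$. ∎

**Remark 5.3 (Examples).** The theorem covers every homogeneous nonmagnetic body with permittivity $n>1$ that satisfies Assumption 2.1. It also covers any lossless object, of arbitrary shape and anisotropy, enclosed in a strictly convex dielectric shell. The thickness and the contrast of the shell may be arbitrarily small, and the gap may be vacuum.

## 6 Stability and generic completeness

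We now drop the surface layer and treat both equations together. Fix $c_0>1$. Let $\mathcal M$ be the set of pairs $(\epsilon,\mu)$ which satisfy Assumption 2.2 and $c_0^{-1}\le\epsilon,\mu\le c_0$. With the $L^1(D)$ distance it is a complete metric space. Every $L^p$ distance with $p<\infty$ gives the same topology.

**Lemma 6.1.** *Let $(\epsilon_j,\mu_j)\to(\epsilon,\mu)$ in $\mathcal M$. Every resonant state of $(\epsilon,\mu)$ is the limit in $L^2(D)$ of finite sums of resonant states of $(\epsilon_j,\mu_j)$.*

*Proof.* Consider a state (2.3), and a ball $\Omega$ containing $\overline D\cup\operatorname{supp}f$. Fix $k_0$ and the cutoffs of Lemma 2.4 for the limit medium, and use them for all $j$.

The multiplication operators $\epsilon_j^{\pm1}$ and $\mu_j^{-1}$ converge strongly. Therefore $R_j(k_0)\to R(k_0)$ strongly, since these resolvents solve uniformly coercive problems on a fixed space. In the Maxwell case the same holds for $(A_j-k_0^2)^{-1}$, if we take $\epsilon_jE\in H(\operatorname{div})$ as the unknown. It then holds for
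$$R_{P_j}(k_0)=R_j(k_0)+(A_j-k_0^2)^{-1}+k_0^{-2}I.$$
By elliptic regularity outside $\overline D$, we have $K_j(k_j)\to K(k)$ strongly whenever $k_j\to k$.

Moreover, $K_j(k_j)f_j$ has a convergent subsequence for every bounded sequence $f_j$. For the terms bounded in $H^1$ this is Rellich's theorem. For the remaining term use the decomposition in Lemma 2.3. Along a subsequence $(E_{1,j},\rho_j)$ converges in $L^2\times H^{-1}$, and then the solutions of (2.2) with coefficients $\epsilon_j$ converge in $H_0^1$.

Suppose that $I+K(k)$ is invertible. Unit vectors with $(I+K_j(k_j))f_j\to0$ would accumulate at a nonzero element of its kernel. So the inverses $(I+K_j(k_j))^{-1}$ exist for large $j$, are uniformly bounded, and converge strongly. On $D$, formula (2.1) becomes
$$R(k)f=k^{-2}\Big(\big(I+k_0^2R(k_0)\big)\zeta_1\big(I+K(k)\big)^{-1}f-f\Big).$$
Hence $R_j(k)f\to R(k)f$ in $L^2(D)$, uniformly on a small circle around $k_*$ on which $I+K$ is invertible. The integrals (2.3) formed with $R_j$ therefore converge. By the residue theorem they are finite sums of resonant states. ∎

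**Theorem 6.2.** *The media in $\mathcal M$ whose resonant states span a dense subspace of $X$ form a dense $G_\delta$ set. The same holds within the closed subset of two-phase media, given by $\epsilon=1+(c_0-1)\mathbf 1_O$ and $\mu=1$ with measurable $O\subset D$.*

*Proof.* Let $\mathcal E(\epsilon,\mu)\subset L^2(D)$ be the span of all resonant states, enlarged by $\nabla H_0^1(D)$ in the Maxwell case. The resonant states are complete in $X$ if and only if $\mathcal E$ is dense in $L^2(D)$. Let $(f_i)$ be a dense sequence in $L^2(D)$. The set in question is
$$\bigcap_{i,l\in\mathbb N}\big\{(\epsilon,\mu):\operatorname{dist}(f_i,\mathcal E(\epsilon,\mu))<1/l\big\},$$
and each of these sets is open by Lemma 6.1.

To prove density, replace a given medium in $D_{2\delta}$ by $\epsilon=c_0$ and $\mu=1$. This preserves the two-phase class and changes the medium by $O(\delta)$ in $L^1$. Theorem 4.2 or Theorem 5.2 applies to the modified medium. ∎
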